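\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage[a4paper,left=2.8cm,right=2.7cm,top=2.7cm,bottom=3.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,lmodern,enumerate}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\dist}{dist}

\title[Minimal Riesz energy of a solid body]{On the minimal Riesz energy of a solid body\\ and its boundary layer}
\author{Claude}
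\date{Autonomous unpublished manuscript}
\keywords{Potential theory; Riesz kernel; Minimal discrete energy; Equilibrium measure; Arcsine distribution; Boundary layer; Thomson problem; Jellium}
\subjclass[2020]{31B15; 31C20; 35R11; 82B05}

\begin{document}
\begin{abstract}
We determine the second term in the large $N$ expansion of the minimal Riesz $s$-energy of $N$ points in a smooth body of $\R^d$, for all $d\geq2$ and $d-2<s<d$. The equilibrium density is then infinite at the boundary, and the familiar order $N^{1+s/d}$ is correct only for $s>\sqrt{d(d-2)}$. Below this value the second term is a surface integral times $N^{2-2/(d+s)}$, and at this value a logarithm appears. For $\sqrt{d(d-2)}<s\leq d-1$ we obtain an expansion with three terms, the surface integral coming third. This covers the radial arcsine distribution, and in particular the Thomson problem in a disk, where the powers are $N^2$, $N^{3/2}$ and $N^{4/3}$. We also show that the number of optimal points on the boundary has exact order $N^{2(d-1)/(d+s)}$. The proofs use the maximum principle, balayage, and a way of cutting and gluing potentials whose cost is explicit.
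\end{abstract}
\maketitle

{\footnotesize\tableofcontents}

\section{Introduction and main results}

This article is about the error made when $N$ repelling points in a body are replaced by the equilibrium measure of the body. For the ball this measure was found by Marcel Riesz, and its density blows up at the boundary. We show that the blow-up produces a term of its own in the minimal energy, which overtakes the usual second term below an explicit exponent (Theorem \ref{th:main} below). We then specialize to the ball (Corollary \ref{co:ball}) and count the points that lie on the boundary (Theorem \ref{th:count}).

We start with notation and some classical facts, for which we refer to \cite{Landkof,BHSbook}. We fix an integer $d\geq2$ and a parameter $d-2<s<d$, and we set
\[
  K(x):=|x|^{-s},\qquad \sigma:=\frac{d-s}{2}\in(0,1).
\]
A \emph{smooth body} $A$ is the closure of a nonempty bounded open subset of $\R^d$ with $\mathcal{C}^\infty$ boundary. Its discrete and continuous minimal energies are
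\[
  \cE(A,N):=\min_{x_1,\ldots,x_N\in A}\sum_{i\neq j}K(x_i-x_j),
  \qquad
  W(A):=\min_{\mu}\iint K(x-y)\,\mu(\mathrm{d}x)\mu(\mathrm{d}y),
\]
where $\mu$ runs over the probability measures on $A$. The unique minimizer $\mu_A$ is the equilibrium measure. Its potential $K*\mu_A$ equals $W(A)$ on $A$, and $\cE(A,N)\sim W(A)N^2$.

\begin{theorem}[Riesz \cite{Riesz}; H\"ormander and Grubb \cite{Grubb}]\label{th:classical}
For a smooth body $A$, the measure $\mu_A$ has density
\begin{equation}\label{eq:density}
  \rho_A(x)=w(x)\dist(x,\partial A)^{-\sigma},\qquad x\in A,
\end{equation}
where $w$ is positive and Lipschitz on $A$. For the closed unit ball $\mathbb{B}$,
\begin{equation}\label{eq:ball}
  \rho_{\mathbb{B}}(x)=\frac{c_{d,s}}{(1-|x|^2)^{\sigma}},\qquad
  c_{d,s}:=\frac{\Gamma(1+\frac s2)}{\pi^{d/2}\Gamma(1-\sigma)},\qquad
  W(\mathbb{B})=\frac{\Gamma(1+\frac s2)\Gamma(\sigma)}{\Gamma(\frac d2)}.
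\end{equation}
\end{theorem}

Appendix \ref{ap:edge} explains how \eqref{eq:density} follows from \cite{Grubb}. For $s=d-1$, \eqref{eq:ball} is the radial arcsine distribution. Chafa\"i, Saff, and Womersley \cite{CSW} proved that it is also, up to dilation, the equilibrium measure for the exponent $d-3$ in a quadratic external field.

When an equilibrium density $\rho$ is bounded and regular, the term after $N^2$ is known in many settings to be $\be\,N^{1+s/d}\int\rho^{1+s/d}$, where $\be=\be_{d,s}$ is the \emph{jellium constant}. To define it, let $G_n$ be the periodization of $K$ with mean zero on the cubic torus of volume $n$, and let $\xi_n:=\lim_{x\to0}(G_n-K)(x)$. Then
\begin{equation}\label{eq:jellium}
  \be:=\inf_{n\geq1}\be_n\in(-\infty,0),
  \qquad
  \be_n:=\xi_n+\frac1n\min_{x_1,\ldots,x_n}\sum_{i\neq j}G_n(x_i-x_j);
\end{equation}
see \cite{HSSS,Lewin} and Appendix \ref{ap:periodic}. For the density \eqref{eq:density} the integral $\int\rho^{1+s/d}$ can diverge. Put
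\[
  s_*:=\sqrt{d(d-2)}<d-1,\qquad
  p:=\frac{d^2-s^2}{2d},\qquad
  q:=2-\frac{2}{d+s},
\]
and define a volume integral and a surface integral by
\[
  V(A):=\int_A\rho_A^{1+s/d}\dd x,
  \qquad
  S(A):=\int_{\partial A}w^{q}\dd\mathcal{H}^{d-1}.
\]
The conditions $V(A)<\infty$, $p<1$, $q<1+s/d$, and $s>s_*$ are all equivalent.

\begin{theorem}[Main result]\label{th:main}
For $d-2<s\leq d-1$ there is a constant $\bb=\bb_{d,s}$, which does not depend on the body, such that for every smooth body $A\subset\R^d$ the following holds as $N\to\infty$.
\begin{enumerate}[(i)]
\item If $d-2<s<s_*$, then $\bb<0$ and
\[
  \cE(A,N)=W(A)N^2+\bb\,S(A)N^{q}+o(N^q).
\]
\item If $d\geq3$ and $s=s_*$, then for some constant $C(A)$,
\[
  \cE(A,N)=W(A)N^2+\frac{2\be}{d+s}S(A)N^{q}\log N+C(A)N^q+o(N^q).
\]
\item If $s_*<s\leq d-1$, then
\[
  \cE(A,N)=W(A)N^2+\be\,V(A)N^{1+s/d}+\bb\,S(A)N^{q}+o(N^q).
\]
\end{enumerate}
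In the remaining range $d-1<s<d$ there is $c=c(d,s)>0$ such that
\begin{equation}\label{eq:twoterms}
  \cE(A,N)=W(A)N^2+\be\,V(A)N^{1+s/d}+O(N^{1+s/d-c}).
\end{equation}
\end{theorem}

The proof is in Section \ref{se:main}. The constant $\bb$ is the minimal energy per unit area of a problem in a half-space, after subtraction of its bulk part; see \eqref{eq:betaL} and \eqref{eq:b}.

The exponent $q$ has a simple meaning. A ball of radius $\varepsilon$ centered on $\partial A$ should hold about $N\varepsilon^{d-\sigma}$ points, so the spacing at the boundary is $\varepsilon=N^{-2/(d+s)}$. The outermost layer then has about $\varepsilon^{1-d}$ points. Each of them contributes about $\varepsilon^{-s}$, for a total of $\varepsilon^{1-d-s}=N^q$. In $\R^3$ the transition takes place at $s_*=\sqrt3$. As $s\downarrow1$ the exponent $q$ tends to $3/2$, the exponent of the second term in the Thomson problem on the sphere. Table \ref{tb:exp} lists other values.

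\begin{table}[htbp]
\centering
\begin{tabular}{c|c|c|c|c|c}
$(d,s)$ & $(2,1)$ & $(3,3/2)$ & $(3,\sqrt3)$ & $(3,2)$ & $(4,3)$\\\hline
volume exponent $1+s/d$ & $3/2$ & $3/2$ & $1+1/\sqrt3$ & $5/3$ & $7/4$\\
surface exponent $q$ & $4/3$ & $14/9$ & $1+1/\sqrt3$ & $8/5$ & $12/7$
\end{tabular}
\medskip
\caption{\label{tb:exp}The two competing exponents in Theorem \ref{th:main}.}
\end{table}

\begin{corollary}[Ball and arcsine distribution]\label{co:ball}
For the unit ball, Theorem \ref{th:main} holds with
\[
  S(\mathbb{B})=\frac{2\pi^{d/2}}{\Gamma(\frac d2)}\bigl(2^{-\sigma}c_{d,s}\bigr)^q
  \quad\text{and, if $s>s_*$,}\quad
  V(\mathbb{B})=c_{d,s}^{1+s/d}\,\frac{\pi^{d/2}\Gamma(1-p)}{\Gamma(1-p+\frac d2)}.
\]
The arcsine case $s=d-1$ falls under (iii) in every dimension. In particular, for $N$ charges in the unit disk with the interaction $1/|x|$,
\begin{equation}\label{eq:disk}
  \cE(\mathbb{B},N)=\frac\pi2N^2+\sqrt{\frac2\pi}\,\be_{2,1}N^{3/2}+\frac{\bb_{2,1}}{2\pi^{1/3}}N^{4/3}+o(N^{4/3}).
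\end{equation}
\end{corollary}

The measure $\mu_A$ gives no mass to $\partial A$. Nevertheless, many optimal points lie exactly on it.

\begin{theorem}[Points on the boundary]\label{th:count}
Let $d-2<s<d$ and let $A$ be a smooth body. There is $C$ such that every configuration $X$ attaining $\cE(A,N)$, $N\geq2$, satisfies
\[
  C^{-1}N^{\frac{2(d-1)}{d+s}}\leq\#(X\cap\partial A)\leq CN^{\frac{2(d-1)}{d+s}}.
\]
\end{theorem}

These two statements are proved in Sections \ref{se:ball} and \ref{se:count}. The disk problem has been studied numerically since \cite{Berezin}. The term $N^{3/2}$ in \eqref{eq:disk} was predicted by a continuum approximation, see \cite{MM}, and the $N^{2/3}$ law for the number of charges on the circle was observed numerically, see \cite{AZ}.

The second term of the minimal energy was identified by Sandier and Serfaty \cite{SS} and Rougerie and Serfaty \cite{RS} for Coulomb kernels, and by Petrache and Serfaty \cite{PS} for $d-2\leq s<d$. These works deal with external fields whose equilibrium density is bounded, which excludes \eqref{eq:density}. Formula \eqref{eq:twoterms} is the expected counterpart of \cite{PS} for a body. Spheres, tori and other manifolds are considered in \cite{BHS,BS,HSSS,BGHM}, and the problem with a prescribed density in $L^{1+s/d}$ in \cite{CP}. We know of no earlier result that identifies the surface term or the transition at $s_*$.

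As in \cite{SS,PS,AS}, we compare the energy with a sum of local energies, and we must repair the charge distribution along the cuts. To reach the third term, the total cost of these repairs has to be $o(N^q)$. We achieve this by first showing that the potential of an optimal configuration is bounded at the local scale, and then cutting the potential itself. The errors are absorbed by a small amount of diffuse charge, an idea related to the fluid layer of Lewin, Lieb, and Seiringer \cite{LLS}. The separation argument in Lemma \ref{le:apriori} follows \cite{DS,HRSV}.

\begin{remark}[What is left open]
We do not compute $\bb$, and we prove $\bb\neq0$ only in case (i). We do not identify the third term for $s>d-1$. A formal computation suggests a further volume term of order $N^{2s/d}$, which exceeds $N^q$ when $s>\sqrt{d(d-1)}$, so (iii) should not extend up to $s=d$. The discrete version of the external field problem of \cite{CSW} is not covered, because we use the maximum principle.
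\end{remark}

\section{Proofs}

We write $\Lambda$ for the multiple of $(-\Delta)^\sigma$ such that $\Lambda K=\delta_0$. Thus
\[
  \Lambda\varphi(x)=\mathrm{p.v.}\!\int(\varphi(x)-\varphi(y))J(x-y)\dd y,\qquad J(x)=c\,|x|^{-d-2\sigma},\quad c>0.
\]
The standard facts that we need are collected in Appendix \ref{ap:tools}. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ never depend on $N$, nor on the parameter $L$ introduced in Section \ref{se:cells}. We identify a configuration $X=\{x_i\}$ with the measure $\sum_i\delta_{x_i}$.

\subsection{Change of scale and bounds on potentials}

Let $\varepsilon:=N^{-1/(d-\sigma)}=N^{-2/(d+s)}$ and
\[
  \Omega:=\varepsilon^{-1}A,\qquad t(x):=\dist(x,\R^d\setminus\Omega),\qquad h(x):=(1+t(x))^{\sigma/d}.
\]
The function $h$ is the local spacing. It is $\frac12$-Lipschitz and equals $1$ outside $\Omega$. The image of $N\mu_A$ under the dilation has density
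\[
  m(x)=w(\varepsilon x)\,t(x)^{-\sigma}\mathbf{1}_\Omega(x).
\]
We have $m\asymp h^{-d}$ where $t\geq1$, and $m(B(x,r))\gtrsim1$ if $x\in\Omega$ and $r\asymp h(x)$. Moreover,
\begin{equation}\label{eq:growth}
  m(B(x,r))\lesssim r^{d-\sigma}\quad(r>0),
  \qquad
  m(B(x,r))\lesssim(r/h(x))^{d-\sigma}\quad(r\leq h(x)).
\end{equation}
For a signed measure $\nu$ let $I(\nu):=\iint_{x\neq y}K(x-y)\,\nu(\mathrm{d}x)\nu(\mathrm{d}y)$. Since $K*m$ is constant on $\Omega$,
\begin{equation}\label{eq:split}
  \cE(A,N)=W(A)N^2+N^q\varepsilon^{d-1}F_N,
  \qquad
  F_N:=\min_{X\subset\Omega,\ \#X=N}I(X-m).
\end{equation}

Suppose that $\Lambda\Phi=\sum_ia_i\delta_{x_i}+g\dd x$. We write $\Phi_i:=\Phi-a_iK(\cdot-x_i)$, extended by continuity at $x_i$, and we define the \emph{energy measure}
\[
  \en_\Phi:=\sum_ia_i\Phi_i(x_i)\delta_{x_i}+\Phi g\dd x.
\]
If $\Phi=K*\nu$, then $\en_\Phi$ has total mass $I(\nu)$.

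Fix a smooth function $0\leq\vartheta\leq1$ supported in $B(0,1)$ and equal to $1$ near $0$, and set $k^{(r)}:=K\vartheta(\cdot/r)$. Then $\Lambda k^{(r)}=\delta_0-\gamma^{(r)}$, where $\gamma^{(r)}$ is smooth, and by scaling
\begin{equation}\label{eq:gamma}
  \int k^{(r)}\dd x\lesssim r^{2\sigma},\qquad
  |\gamma^{(r)}(x)|\lesssim r^{2\sigma}(r+|x|)^{-d-2\sigma}.
\end{equation}

\begin{definition}
A \emph{scale} is a $\frac12$-Lipschitz function $h\geq1$ on $\R^d$. A function $\Phi$ is \emph{tame at scale $h$}, with constant $M$, if
\[
  \Phi=\psi+\sum_ik_i,\qquad k_i:=k^{(r_i)}(\cdot-x_i),
\]
where the balls $B(x_i,r_i)$ are disjoint, $h(x_i)/M\leq r_i\leq h(x_i)$, and
\[
  |\psi(x)|\leq Mh(x)^{-s},\qquad
  |\psi(x)-\psi(y)|\leq Mh(x)^{-s-\sigma}|x-y|^\sigma\quad\text{if }|x-y|\leq h(x).
\]
\end{definition}

For such a function $\Phi_i(x_i)=\psi(x_i)$. We may shrink the radii by a fixed factor at the price of a larger $M$. Hence tameness is preserved when $h$ is replaced by a comparable scale, and under $\Phi\mapsto u^s\Phi(u\,\cdot)$ with $u\asymp1$.

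\begin{lemma}[Optimal potentials are tame]\label{le:apriori}
Consider one of the following two situations.
\begin{enumerate}[(a)]
\item $X\subset\Omega$ is finite, $\tau\asymp1$, and $\Phi=K*(X-\tau m)$ is nonnegative on $\Omega$.
\item $X$ and $\Phi\geq0$ are periodic, $\Lambda\Phi=X-1$, and $h\equiv1$.
\end{enumerate}
If $\Phi_i(x_i)\leq C_0h(x_i)^{-s}$ for all $i$, then $\Phi$ is tame at scale $h$, with a constant that is independent of $N$ and of the period.
\end{lemma}

\begin{proof}
We write $m$ for the background in both cases, that is, for $\tau m$ or $1$. In case (a), balayage gives $\Phi(y)=\int\Phi\dd P_y\geq0$ for $y\notin\Omega$ (Appendix \ref{ap:bal}). So $\Phi\geq0$ on $\R^d$.

\emph{Separation.} Let $G$ be obtained from $\Phi$ by subtracting the potentials of one or two points of $X$. Then $\Lambda G\geq-m$. We apply \eqref{eq:poisson} in $B(x,h(x))$ and use $\Phi\geq0$, \eqref{eq:growth} and \eqref{eq:holder}. This gives
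\begin{equation}\label{eq:lower}
  G(x)\geq-Ch(x)^{-s},\qquad x\in\R^d.
\end{equation}
Removing $x_i$ and $x_j$ and taking $x=x_i$, we get $K(x_i-x_j)=\Phi_i(x_i)-G(x_i)\lesssim h(x_i)^{-s}$. So the balls $B(x_i,4r_i)$ are disjoint for $r_i:=c_1h(x_i)$, where $c_1$ is a small constant.

\emph{Bound near the points.} We have $\Phi_i\geq-Ch(x_i)^{-s}$ on all of $\R^d$. This follows from \eqref{eq:lower} in $B(x_i,h(x_i))$ and from $\Phi\geq0$ outside this ball. With $B:=B(x_i,4r_i)$, the function $\Phi_i+K*(\mathbf{1}_Bm)+Ch(x_i)^{-s}$ is therefore nonnegative on $\R^d$. It is $\Lambda$-harmonic in $B$, and its value at $x_i$ is $O(h(x_i)^{-s})$. By the Harnack inequality, $|\Phi_i|\lesssim h(x_i)^{-s}$ on $B(x_i,2r_i)$.

Let $\phi_r$ be a standard mollifier supported in $B(0,r)$. The last bound implies
\begin{equation}\label{eq:near}
  \Phi*\phi_r(y)\lesssim r^{-s}\qquad\text{if }|y-x_i|\leq r\leq r_i.
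\end{equation}

\emph{Bound on averages.} Take first $r=c_1$. The smooth function $\Phi*\phi_r$ is periodic or vanishes at infinity, so it has a maximum. It is not constant, so at a maximum point $(X-m)*\phi_r=\Lambda(\Phi*\phi_r)>0$. This point is thus within distance $r$ of $X$, and \eqref{eq:near} gives $\Phi*\phi_r\lesssim1$. Since $\Phi\geq0$, there is $C_1$ such that $\Phi*\phi_r\leq C_1$ for all $r\geq c_1$.

In case (a), let now $t=t(x)$ be large, and let $r$ be a small multiple of $h(x)$. The function
\[
  \Phi*\phi_r-C_1\bigl(1-\vartheta(2(\cdot-x)/t)\bigr)
\]
is nonnegative at $x$ and nonpositive outside $B(x,t/2)$. It has a maximum at some $y$ with $|y-x|\leq t/2$. Applying $\Lambda$ at $y$ gives
\[
  X*\phi_r(y)\geq m*\phi_r(y)-Ct^{-2\sigma}\geq ct^{-\sigma}-Ct^{-2\sigma}>0.
\]
By \eqref{eq:near}, $\Phi*\phi_r(x)\leq\Phi*\phi_r(y)\lesssim h(x)^{-s}$. In all cases, then, the average of $\Phi$ over $B(x,h(x))$ is $O(h(x)^{-s})$ for every $x$.

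\emph{Conclusion.} Write $h=h(x)$ and $B=B(x,h)$. The bounds on averages give
\[
  \int\frac{h^{2\sigma}\,\Phi(y)}{(h+|y-x|)^{d+2\sigma}}\dd y\lesssim h^{-s}.
\]
Indeed, when $t=t(x)$ is large the region $|y-x|>t/2$ contributes $O(h^{2\sigma}t^{-2\sigma})=O(h^{-s}t^{-\sigma})$. The measure $\mathbf{1}_B(X-m)$ has bounded total variation. So, by \eqref{eq:interior}, the function $G:=\Phi-K*(\mathbf{1}_B(X-m))$ satisfies $|G|+h|\nabla G|\lesssim h^{-s}$ on $B(x,h/2)$. On this ball
\[
  \psi=G-K*(\mathbf{1}_Bm)+\sum_{x_i\in B}\bigl(K(\cdot-x_i)-k_i\bigr).
\]
The sum has a bounded number of smooth terms, and the middle term is controlled by \eqref{eq:growth} and \eqref{eq:holder}. The required bounds on $\psi$ follow.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{se:main}

We divide $\Omega$ into cells, bound the cost of gluing potentials across them, and then prove matching lower and upper bounds.

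\subsubsection{Cutting a potential}

For a tame $\Phi$ and $\chi\in\mathcal{C}^\infty_c(\R^d)$ with $0\leq\chi\leq1$, we set
\[
  \Phi_\chi:=\chi\psi+\sum_i\chi(x_i)k_i.
\]

\begin{lemma}[Cutting]\label{le:cut}
Let $\Phi$ be tame at a scale $h$. Then $R:=\Lambda\Phi_\chi-\chi\Lambda\Phi$ is a function. Suppose that $D\geq2h(x)$, that $|\nabla\chi|\leq\lambda\lesssim D^{-1}$ and $|\nabla^2\chi|\lesssim D^{-2}$ on $B(x,D)$, and that $h\geq h_0\geq1$ on $B(x,T)$, where $h_0\leq T\leq\infty$. Then
\begin{align}
  |R(x)|&\lesssim\lambda h_0^{1-d}\log(D/h_0)+h_0^{-s}D^{-2\sigma}+T^{-2\sigma},\label{eq:cut}\\
  \int_{|y-x|>D}\Bigl(h^{-s}+\sum_ik_i\Bigr)(y)\,J(x-y)\dd y&\lesssim h_0^{-s}D^{-2\sigma}+T^{-2\sigma}.\label{eq:tail}
\end{align}
\end{lemma}

\begin{proof}
With $\gamma_i:=\gamma^{(r_i)}(\cdot-x_i)$ we have
\[
  R(x)=\psi(x)\Lambda\chi(x)+\int(\chi(x)-\chi(y))(\psi(y)-\psi(x))J(x-y)\dd y+\sum_i(\chi(x)-\chi(x_i))\gamma_i(x).
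\]
The first term is $O(h_0^{-s}D^{-2\sigma})$. In the integral, the region $|y-x|>T$ contributes $O(T^{-2\sigma})$, since $\psi$ is bounded. For $|y-x|\leq T$ we have $|\psi(y)-\psi(x)|\lesssim h_0^{-s}\min(1,|x-y|/h_0)^\sigma$. We bound $|\chi(x)-\chi(y)|$ by $\lambda|x-y|$ in $B(x,D)$ and by $1$ outside. Since $s+2\sigma=d$, the contribution is at most a constant times
\[
  \lambda h_0^{1-d}+\lambda h_0^{-s}\int_{h_0}^Dr^{-2\sigma}\dd r+h_0^{-s}D^{-2\sigma}.
\]
The middle term is bounded by the first term of \eqref{eq:cut} if $\sigma\geq1/2$, and by the second if $\sigma<1/2$.

For the sum, \eqref{eq:gamma} gives
\[
  |\gamma_i(x)|\lesssim\int_{B(x_i,r_i)}h(x_i)^{-s}(r_i+|x-x_i|)^{-d-2\sigma}\dd y,
\]
and $r_i+|x-x_i|\asymp r_i+|x-y|$ on $B(x_i,r_i)$. These balls are disjoint, and those with $|x-x_i|\leq D$ lie in $B(x,2D)$. So the sum is bounded by the same integrals. The same comparison, with the first bound in \eqref{eq:gamma}, proves \eqref{eq:tail}.
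\end{proof}

\subsubsection{Cells and cutoffs}\label{se:cells}

Let $\alpha:=\min(1,2\sigma)$, and fix exponents $\kappa$ and $\omega$ with
\begin{equation}\label{eq:kappa}
  0<\kappa<\min\Bigl(\alpha-\sigma,\ \frac{\alpha}{1+\alpha}\Bigl(1-\frac\sigma d\Bigr)\Bigr),
  \qquad \sigma+\kappa<\omega<\alpha.
\end{equation}
In particular $\kappa<\sigma$. When $s\leq d-1$, that is, $\sigma\geq1/2$, we also require
\begin{equation}\label{eq:summable}
  \kappa+p>1.
\end{equation}
This is possible. Indeed $\alpha=1$ and $p=2\sigma(1-\frac\sigma d)>\sigma$, while
\[
  p+\tfrac12\bigl(1-\tfrac\sigma d\bigr)\geq\bigl(1-\tfrac\sigma2\bigr)\bigl(2\sigma+\tfrac12\bigr)\geq\tfrac98.
\]
When $s>d-1$ we require $\kappa+p<1$ instead.

Let $L$ be large. We always let $N\to\infty$ with $L$ fixed, and $o(1)$ refers to this limit. Put
\[
  u(x):=w(\varepsilon x)^{-1/(d-\sigma)}\asymp1,\qquad \Omega_L:=\{x\in\Omega:t(x)>Lu(x)\}.
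\]
Fix smooth nondecreasing functions $f$ and $f_0$ that vanish on $(-\infty,1]$ and satisfy $f(r)=1-r^{-\alpha}$ and $f_0(r)=1$ for $r\geq2$.

\emph{Bulk cells.} Among the maximal dyadic cubes $Q$ whose side is at most $\inf_Qt^{1-\kappa}/\log t$, we keep those contained in $\{t>Lu+1\}$. Let $t_Q$ be the value of $t$ at the center of $Q$, and let $\ell_Q:=t_Q^{\sigma/d}\log t_Q$. The side of $Q$ is comparable to $t_Q^{1-\kappa}/\log t_Q$. As $|\nabla\log m|\lesssim1/t$,
\begin{equation}\label{eq:osc}
  |m(x)-m(y)|\lesssim m(x)\,t_Q^{-\kappa}/\log t_Q,\qquad x,y\in Q.
\end{equation}
We define on $Q$, and extend by zero,
\[
  \chi_Q(x):=(1-t_Q^{-\kappa})\prod_{\text{faces }E}f\bigl(\dist(x,E)/\ell_Q\bigr).
\]

\emph{Edge cells.} The model is the box $\Pi_L:=(0,L^2)^{d-1}\times(-3L,L)$, with the cutoff
\[
  \chi_L(x):=(1-L^{-\kappa})\,f\Bigl(\frac{L-x_d}{L^{\sigma/d}\log L}\Bigr)\prod_{E}f_0\bigl(\dist(x,E)/L\bigr),
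\]
where $E$ runs over the faces other than the top face $\{x_d=L\}$.

Using grids in finitely many charts, divide $\partial\Omega$ into pieces of diameter $O(\varepsilon^{-1/3})$ whose relative boundaries have total $(d-2)$-measure $o(\varepsilon^{1-d})$. Pick a point $z$ in each piece. The piece lies within $O(\varepsilon^{1/3})$ of the tangent plane at $z$. Tile this plane by cubes of side $u(z)L^2$. Keep those that lie in the projection of the piece, at distance at least $1$ from the boundary of this projection. For each of them take a similarity $\Theta$ of ratio $u(z)$ that maps $(0,L^2)^{d-1}\times\{0\}$ onto it and maps the direction $e_d$ to the inner normal. The edge cell is $Q:=\Theta(\Pi_L)$, and we set
\[
  \chi_Q:=\chi_L\circ\Theta^{-1},\qquad u_Q:=u(z),\qquad \ell_Q:=L^{\sigma/d}\log L.
\]

For large $N$ all cells are disjoint, and the edge cells cover all but a fraction $o(1)$ of $\partial\Omega$. Since $u^{1-d-s}=w^q$,
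\begin{equation}\label{eq:riemann}
  \varepsilon^{d-1}L^{2(d-1)}\sum_{Q\text{ edge}}u_Q^{-s}=S(A)+o(1).
\end{equation}
Uniformly over the edge cells, $\Theta^{-1}(\Omega)$ converges locally to $\{x_d\geq0\}$. By the choice of $u$,
\begin{equation}\label{eq:flat}
  m_\Theta:=u_Q^d\,m\circ\Theta\longrightarrow m_0:=x_d^{-\sigma}\mathbf{1}_{x_d>0}
\end{equation}
in $L^1_{\mathrm{loc}}(\R^d)$ and locally uniformly in $\{x_d>0\}$.

\emph{The cost.} Set
\[
  \eta:=1-\sum_Q\chi_Q,\qquad \cC(E):=\int_{E}\eta\,m\,h^{-s}\dd x.
\]
Below, $\eta$ will be roughly the proportion of the charge that is made diffuse. It satisfies $\eta\gtrsim(L+t)^{-\kappa}$, and $\eta\asymp\eta(x)$ on $B(x,h(x))$.

By \eqref{eq:kappa} we have $\alpha(1-\kappa-\frac\sigma d)>\kappa$, so the average of $\eta$ over a bulk cell is $O(t_Q^{-\kappa})$. Also $mh^{-s}\asymp t^{-p}$ for $t\geq1$, and $|\{x\in\Omega:t\leq r\}|\lesssim r\varepsilon^{1-d}$. The part of $\Omega_L$ outside the bulk cells lies in a shell of thickness $O(L^{1-\kappa})$ on which $t\asymp L$. Hence
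\begin{equation}\label{eq:costbulk}
  \cC(\Omega_L)\lesssim
  \begin{cases}
    \varepsilon^{1-d}L^{1-\kappa-p}&\text{if }\kappa+p>1,\\
    \varepsilon^{\kappa+p-d}&\text{if }\kappa+p<1.
  \end{cases}
\end{equation}
The average of $1-\chi_L$ over the section of $\Pi_L$ at height $x_d\in(0,L)$ is at most a constant times $L^{-\kappa}+\min(1,\ell_Q/(L-x_d))^\alpha$. We integrate this against $x_d^{-\sigma}(1+x_d)^{-\sigma s/d}$ and use \eqref{eq:flat}. This gives
\begin{equation}\label{eq:costedge}
  \varepsilon^{d-1}\cC(\Omega\setminus\Omega_L)\lesssim L^{1-\kappa-p}+L^{-\kappa}\log L+o(1).
\end{equation}

Finally, let $\psi+\sum_ik_i$ be tame at scale $h$, with its points in $\Omega$. Then $m(B(x_i,r_i))\gtrsim1$ and $\int k_i\,m\dd x\lesssim h(x_i)^{-s}$. Therefore
\begin{equation}\label{eq:local}
  \eta(x_i)|\psi(x_i)|+\int\eta\,k_i\,m\dd x\lesssim\cC(B(x_i,r_i)),
  \qquad
  \int_E\eta\,|\psi|\,m\dd x\lesssim\cC(E).
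\end{equation}

\subsubsection{Gluing}

\begin{lemma}[Gluing]\label{le:glue}
For each cell $Q$ in some family of cells, let $\Phi^Q$ be a tame function. Assume that the constants are bounded and that the scale of $\Phi^Q$ is comparable to $h$ on $Q$ and on the balls $B(x,t(x)/2)$, $x\in Q$. Assume also that
\[
  \Lambda\Phi^Q=X^Q-m^Q\quad\text{in }Q,\qquad X^Q\subset\Omega,\qquad |m^Q-m|\leq\eta m/4\quad\text{in }Q.
\]
Let $\Psi:=\sum_Q\Phi^Q_{\chi_Q}$. If $L$ is large and $N\geq N_0(L)$, then $\Lambda\Psi=\sum_Q\chi_Q(X^Q-m^Q)+R$, where
\begin{align}
  |R|&\leq\eta m/4&&\text{on }\Omega,\label{eq:Rin}\\
  |R(y)|&\lesssim(L+t')^{-\omega}(1+\varepsilon t')^{-d}&&\text{if }t':=\dist(y,\Omega)>0.\label{eq:Rout}
\end{align}
Moreover, for each $Q$ in the family,
\begin{equation}\label{eq:energyglue}
  \Bigl|\en_\Psi(Q\cap\Omega)-\int\chi_Q\dd\en_{\Phi^Q}\Bigr|+\int_Q|\Psi|\,\eta\,m\dd x\lesssim\cC(Q).
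\end{equation}
If $Q$ is a bulk cell, then \eqref{eq:Rin} on $Q$ and \eqref{eq:energyglue} also hold when $\Psi$ is the periodic extension of $\Phi^Q_{\chi_Q}$ with fundamental domain $Q$.
\end{lemma}

\begin{proof}
The function $\Phi^Q_{\chi_Q}$ is supported in $Q$, at distance $\gtrsim\ell_Q$ from its faces. For an edge cell the distance is $\gtrsim L$ from all faces but the top. At a point $x$, we bound the contribution to $R$ of the cell containing $x$, if any, by \eqref{eq:cut}. We choose $D$ so that the pieces from all other cells vanish on $B(x,D)$. Their sum is dominated by $Ch^{-s}+\sum_ik_i$, with disjoint balls of radii comparable to $h$, so \eqref{eq:tail} bounds their contribution. Let $c_0:=\frac12\min u$.

\emph{Points with $t(x)\geq c_0L$.} We take $T=t(x)/2$ and $h_0\asymp h=h(x)$. If $x$ is in a bulk cell $Q$, let $D$ be a small multiple of $\dist(x,\partial Q)+\ell_Q$. If $x$ is in an edge cell, use the distance to the top face instead. In both cases
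\[
  \eta(x)\gtrsim t^{-\kappa}+(\ell_Q/D)^\alpha,\qquad
  \lambda\lesssim(\ell_Q/D)^\alpha D^{-1}+t^{-1},\qquad
  D\gtrsim\ell_Q\asymp h\log t.
\]
Since $m\asymp h^{-d}\asymp t^{-\sigma}$, we get
\[
  \frac{|R(x)|}{m(x)}\lesssim\Bigl(\frac{\ell_Q}{D}\Bigr)^\alpha\frac hD\log\frac Dh+\frac{h\log t}{t}+\Bigl(\frac hD\Bigr)^{2\sigma}+t^{-\sigma}.
\]
Each term divided by $\eta(x)$ tends to zero uniformly as $L\to\infty$, because $\alpha\leq2\sigma$ and $\kappa<\min(\sigma,1-\frac\sigma d)$. If $x$ is in no cell, then $\eta(x)=1$, we take $D\asymp h\log t$, and only the last two terms are present.

\emph{Points with $t(x)<c_0L$, including those outside $\Omega$.} We take $h_0=1$, $T=\infty$, $\lambda\asymp L^{-1}$, and $D$ a small multiple of $L$. Then $|R(x)|\lesssim L^{-\alpha}\log L\lesssim L^{-\omega}$. In $\Omega$ we have $\eta m\gtrsim L^{-\kappa-\sigma}$ at such points, so \eqref{eq:Rin} holds. If $t'$ exceeds a large multiple of $L$, then $\Psi$ vanishes on $B(y,t'/2)$. Hence $|R(y)|\lesssim t'^{-2\sigma}$. Also $|R(y)|\lesssim\varepsilon^{-d}t'^{-d-2\sigma}$, because $\int|\Psi|\lesssim\varepsilon^{-d}$. This proves \eqref{eq:Rout}.

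\emph{Energy.} On $Q$ we have
\[
  \en_\Psi=\sum_i\chi_Q(x_i)^2\psi(x_i)\delta_{x_i}+\Psi(R-\chi_Qm^Q)\dd x,
  \qquad
  |\Psi-\Phi^Q|\lesssim\eta\Bigl(|\psi|+\sum_ik_i\Bigr).
\]
So \eqref{eq:energyglue} follows from \eqref{eq:Rin} and \eqref{eq:local}. Only balls $B(x_i,r_i)$ contained in $Q$ are involved.

For the periodic extension the argument is the same. The other pieces are now translates of $\Phi^Q_{\chi_Q}$, and we apply \eqref{eq:tail} to them with the constant scale $t_Q^{\sigma/d}$.
\end{proof}

\subsubsection{The half-space problem}

Let $\cK_M$ be the set of functions $\Phi$ that are tame at scale $(1+(x_d)_+)^{\sigma/d}$ with constant $M$ and satisfy $\Lambda\Phi=X-m_0$ for some $X\subset\{x_d\geq0\}$. We define
\begin{equation}\label{eq:betaL}
  \beta_L:=L^{-2(d-1)}\inf_{\Phi\in\cK_M}\int\chi_L\dd\en_\Phi.
\end{equation}
This number depends on $M$ but not on $A$. It is finite as soon as $\cK_M$ is nonempty.

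We will use the following continuity property twice. Consider tame functions with bounded constants and with background $m_\Theta$ in $\Pi_L$. Suppose that their points and radii converge and that their regular parts $\psi$ converge locally uniformly. Then the integrals $\int\chi_L\dd\en_\Phi$ converge to that of the limit. This follows from \eqref{eq:flat}, because by \eqref{eq:growth} and \eqref{eq:holder} the singularities of the $k_i$ are uniformly integrable with respect to $m_\Theta$.

\subsubsection{Lower bound}

Let $X$ minimize $I(X-m)$ among the finite subsets of $\Omega$ of any cardinality. A minimizer exists, since $I(X-m)$ grows quadratically in $\#X$. Let $\Phi:=K*(X-m)$. Adding a point $x\in\Omega$ changes the energy by $2\Phi(x)$, and removing $x_i$ changes it by $-2\Phi_i(x_i)$. So $\Phi\geq0$ on $\Omega$ and $\Phi_i(x_i)\leq0$, and $\Phi$ is tame by Lemma \ref{le:apriori}. By \eqref{eq:local},
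\begin{equation}\label{eq:lb1}
  F_N\geq I(X-m)=\en_\Phi(\Omega)\geq\sum_Q\int\chi_Q\dd\en_\Phi-C\,\cC(\Omega).
\end{equation}

\emph{Bulk cells.} Let $\Psi$ be the periodic extension of $\Phi_{\chi_Q}$. Choose $\varrho$ within $|Q|^{-1}$ of the value of $m$ at the center of $Q$, such that $\varrho|Q|$ is an integer. By \eqref{eq:osc} and \eqref{eq:kappa}, $|\varrho-m|\leq\eta m/4$ on $Q$ for large $L$. By Lemma \ref{le:glue}, on $Q$,
\[
  \varrho+\Lambda\Psi=\chi_QX+(\varrho-\chi_Qm+R)\dd x,
  \qquad \varrho-\chi_Qm+R\geq\eta m/2\geq0.
\]
Lemma \ref{le:periodic} gives $\en_\Psi(Q)\geq\be\,\varrho^{1+s/d}|Q|$. With \eqref{eq:energyglue}, this yields
\begin{equation}\label{eq:lb2}
  \int\chi_Q\dd\en_\Phi\geq\be\int_Qm^{1+s/d}\dd x-C\,\cC(Q).
\end{equation}

\emph{Edge cells.} Take any sequence $N\to\infty$ and one edge cell for each $N$. The functions $u_Q^s\,\Phi\circ\Theta$ are uniformly tame and have background $m_\Theta$. Along a subsequence their points, radii and regular parts converge locally. The equation passes to the limit, since these functions have bounded averages on unit balls. So the limit belongs to $\cK_M$ whenever $M\geq M_A$, where $M_A$ depends only on $A$, $d$ and $s$. We fix such an $M$. By the continuity property,
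\[
  \int\chi_Q\dd\en_\Phi\geq u_Q^{-s}L^{2(d-1)}\beta_L-o(1)
\]
uniformly over the edge cells. Combining this with \eqref{eq:riemann}, \eqref{eq:lb1} and \eqref{eq:lb2}, we obtain
\begin{equation}\label{eq:LB}
  F_N\geq\be\int_{\Omega_L}m^{1+s/d}\dd x+\varepsilon^{1-d}\bigl(\beta_LS(A)-o(1)\bigr)-C\,\cC(\Omega).
\end{equation}

\subsubsection{Upper bound}

We choose a good potential in each cell and glue these together.

\emph{Bulk cells.} Choose $n$ with $\be_n\leq\be+\varepsilon^d$ and a minimizing configuration in \eqref{eq:jellium}. Let $\Phi$ be the function $\sum_jG_n(\cdot-x_j)$ minus its minimum. Each $x_i$ minimizes $\sum_{j\neq i}G_n(\cdot-x_j)$. Moreover $G_n\geq-C$ and $|\xi_n|\leq C$. Hence $\Phi_i(x_i)\leq C$, and by Lemma \ref{le:apriori}, $\Phi$ is tame at scale $1$ uniformly in $n$. The mean of $\en_\Phi$ per unit volume is $\be_n$.

Dilate this configuration so that its density is the value $m^Q$ of $m$ at the center of $Q$. Averaging over translations and using \eqref{eq:osc}, we find a translate whose potential $\Phi^Q$ satisfies
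\[
  \int\chi_Q\dd\en_{\Phi^Q}\leq\be_n(m^Q)^{1+s/d}\int\chi_Q\dd x
  \leq\be\int_Qm^{1+s/d}\dd x+C\,\cC(Q).
\]
Here we also used $\varepsilon^d\lesssim\eta$.

\emph{Edge cells.} Fix $\zeta>0$ and $\Phi\in\cK_M$ with $\int\chi_L\dd\en_\Phi\leq L^{2(d-1)}(\beta_L+\zeta)$. We adapt $\Phi$ to the curved boundary. Choose $a=o(1)$, $a>0$, such that $\Pi_L\cap\{x_d\geq a\}\subset\Theta^{-1}(\Omega)$ for all edge cells. Put
\[
  \Phi':=\Phi(\cdot-ae_d)+v,\qquad
  v:=K*\bigl(\mathbf{1}_{\Pi_L}(m_0(\cdot-ae_d)-m_\Theta)\bigr).
\]
In $\Pi_L$, the points of $\Phi'$ lie in $\Theta^{-1}(\Omega)$ and its background is $m_\Theta$.

By \eqref{eq:growth} and \eqref{eq:holder}, the $\sigma$-H\"older seminorm of $v$ is bounded independently of $L$. By \eqref{eq:flat}, $v$ tends to zero uniformly, and its seminorm on $\{x_d\geq1\}$ tends to zero. Far from $\Pi_L$ we have $|v|+|x||\nabla v|\leq o(1)|x|^{-s}$. So for large $N$ the function $\Phi'$ is tame, with a constant independent of $L$. We take $\Phi^Q:=u_Q^{-s}\Phi'\circ\Theta^{-1}$ and $m^Q:=m$. By the continuity property,
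\[
  \int\chi_Q\dd\en_{\Phi^Q}\leq u_Q^{-s}L^{2(d-1)}(\beta_L+\zeta)+o(1).
\]

\emph{Removing the charge outside $\Omega$.} Let $\Psi$ and $R$ be given by Lemma \ref{le:glue}. Since $\Psi$ is integrable and has compact support, $\Lambda\Psi$ has total mass zero and $K*\Lambda\Psi=\Psi$. We sweep its exterior part onto $\Omega$ with the probability densities $\widehat P_y$ of Lemma \ref{le:bal}:
\[
  \nu:=\mathbf{1}_\Omega\Lambda\Psi+g\dd x,\qquad g(x):=\int_{\R^d\setminus\Omega}R(y)\widehat P_y(x)\dd y.
\]
Then $\nu$ has mass zero, and $K*\nu-\Psi$ is constant on $\Omega$.

Let us bound $g(x)$. Since $\omega<1$, \eqref{eq:Rout} gives
\[
  \int_{B(x,r)\setminus\Omega}|R|\dd y\lesssim r^d(L+r)^{-\omega},\qquad
  \int_{\R^d\setminus\Omega}|R|\dd y\lesssim\varepsilon^{\omega-d},
\]
and the first integral vanishes for $r<t(x)$. We apply \eqref{eq:bal} and sum over dyadic values of $r$. Since $\omega>\sigma+\kappa$, for large $L$,
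\[
  |g|\lesssim t^{-\sigma}\bigl((L+t)^{\sigma-\omega}+\varepsilon^{\omega-\sigma}\bigr),
  \qquad\text{and so}\qquad |g|\leq\eta m/4.
\]
It follows that
\[
  m+\nu=\sum_Q\chi_QX^Q+\Bigl(m-\sum_Q\chi_Qm^Q+R+g\Bigr)\mathbf{1}_\Omega\dd x
\]
is a positive measure on $\Omega$ with mass $N$. Its atoms have mass at most $1$, and its diffuse part is $O(m)$. Lemma \ref{le:round} gives $F_N\leq I(\nu)$. As $\nu$ has mass zero, the constant $K*\nu-\Psi$ does not contribute to $I(\nu)$, and therefore
\[
  F_N\leq I(\nu)=\en_\Psi(\Omega)+\int\Psi g\dd x\leq\sum_Q\Bigl(\int\chi_Q\dd\en_{\Phi^Q}+C\,\cC(Q)\Bigr)
\]
by \eqref{eq:energyglue}. Since $\zeta$ is arbitrary,
\begin{equation}\label{eq:UB}
  F_N\leq\be\int_{\Omega_L}m^{1+s/d}\dd x+\varepsilon^{1-d}\bigl(\beta_LS(A)+o(1)\bigr)+C\,\cC(\Omega).
\end{equation}
The same construction with the bulk cells alone gives
\begin{equation}\label{eq:UB0}
  F_N\leq\be\int_{\Omega_L}m^{1+s/d}\dd x+C\,\cC(\Omega_L).
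\end{equation}

\subsubsection{Completion of the proof}

Let $Z(L):=L^{1-p}/(1-p)$ if $p\neq1$, and $Z(L):=\log L$ if $p=1$. We have $m^{1+s/d}=w(\varepsilon\,\cdot)^{1+s/d}t^{-p}$ and $w^{1+s/d}u^{1-p}=w^q$. Integrating in normal coordinates near the boundary, and using that $w$ is Lipschitz, we find
\begin{equation}\label{eq:bulkint}
  \varepsilon^{d-1}\int_{\Omega_L}m^{1+s/d}\dd x=B_N-Z(L)S(A)+o(1),
  \qquad
  B_N:=\begin{cases}
    \varepsilon^{p-1}V(A)&\text{if }p<1,\\
    S(A)\log\frac1\varepsilon+C'(A)&\text{if }p=1,\\
    0&\text{if }p>1,
  \end{cases}
\end{equation}
where $C'(A)$ does not depend on $L$. Note that $N^q\varepsilon^{p-1}=N^{1+s/d}$ and $\log\frac1\varepsilon=\frac{2}{d+s}\log N$.

Suppose that $s\leq d-1$, so that \eqref{eq:summable} holds, and let $a_N:=\varepsilon^{d-1}F_N-\be B_N$. By \eqref{eq:LB}, \eqref{eq:UB}, \eqref{eq:costbulk} and \eqref{eq:costedge}, for all large $L$,
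\[
  \limsup_{N\to\infty}\bigl|a_N-(\beta_L-\be Z(L))S(A)\bigr|\lesssim L^{1-\kappa-p}+L^{-\kappa}\log L.
\]
The right-hand side tends to zero as $L\to\infty$, and $a_N$ does not depend on $L$. Hence
\begin{equation}\label{eq:b}
  \bb:=\lim_{L\to\infty}\bigl(\beta_L-\be Z(L)\bigr)
\end{equation}
exists and is finite, and $a_N\to\bb S(A)$.

By its definition, $\bb$ can depend on $M$ but not on $A$. Applied to the unit ball, the convergence of $a_N$ shows that $\bb$ is the same for all $M\geq M_{\mathbb{B}}$. For a general body we take $M\geq\max(M_A,M_{\mathbb{B}})$. So $\bb$ depends only on $d$ and $s$. The expansions (i), (ii) and (iii) now follow from \eqref{eq:split}.

If $p>1$, then \eqref{eq:UB0}, \eqref{eq:costbulk} and \eqref{eq:bulkint} give
\[
  \bb\leq\frac{\be}{p-1}L^{1-p}+CL^{1-p-\kappa}.
\]
Since $\be<0$, this is negative for large $L$.

Finally let $s>d-1$, so that $\kappa+p<1$. With one fixed large $L$, the same bounds give $\varepsilon^{d-1}F_N=\be V(A)\varepsilon^{p-1}+O(\varepsilon^{p+\kappa-1})$. This is \eqref{eq:twoterms} with $c=2\kappa/(d+s)$.\hfill\qedsymbol

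\subsection{Proof of Corollary \ref{co:ball}}\label{se:ball}

By \eqref{eq:ball}, $w=2^{-\sigma}c_{d,s}$ on the unit sphere, which gives $S(\mathbb{B})$. The value of $V(\mathbb{B})$ comes from the beta integral $\int_{\mathbb{B}}(1-|x|^2)^{-p}\dd x=\pi^{d/2}\Gamma(1-p)/\Gamma(1-p+\frac d2)$. For $(d,s)=(2,1)$ we have $c_{2,1}=\frac1{2\pi}$, $p=\frac34$ and $q=\frac43$, and \eqref{eq:disk} follows.\hfill\qedsymbol

\subsection{Proof of Theorem \ref{th:count}}\label{se:count}

We may assume that $0\in A$. Let $X\subset\Omega$ be the dilated optimal configuration, and let $U_i:=K*(X-\delta_{x_i})$. On $\Omega$ we have $K*m=N\varepsilon^sW(A)$. Define $\tau$ by
\[
  \min_\Omega K*X=\tau N\varepsilon^sW(A).
\]
Integration against $m$ gives $\tau\leq1$. Since $x_i$ minimizes $U_i$ on $\Omega$, we have $U_i(x_i)\leq\min_\Omega K*X$. Summing over $i$ gives $\tau\geq\cE(A,N)/(W(A)N^2)\gtrsim1$. So Lemma \ref{le:apriori} applies to $\Phi:=K*(X-\tau m)$. In particular the points are at mutual distances $\gtrsim1$, and $\#(X\cap\partial\Omega)\lesssim\varepsilon^{1-d}$.

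For the lower bound we first estimate the force on a point. The function
\[
  U_i-\tau K*m(x_i)=\Phi_i+\tau\bigl(K*m-K*m(x_i)\bigr)
\]
is $\Lambda$-harmonic in a ball of fixed radius around $x_i$. On the right, $|\Phi_i|$ has bounded averages on unit balls, and the second term is $O(|\cdot-x_i|^\sigma)$ by \eqref{eq:growth} and \eqref{eq:holder}. So \eqref{eq:interior} gives $|\nabla U_i(x_i)|\lesssim1$.

At interior points $\nabla U_i(x_i)=0$. By the homogeneity of $K$,
\[
  \varepsilon^{-d}=\varepsilon^sN^2\asymp\frac s2\sum_{i\neq j}K(x_i-x_j)=-\sum_ix_i\cdot\nabla U_i(x_i)\lesssim\varepsilon^{-1}\#(X\cap\partial\Omega).
\]
Thus $\#(X\cap\partial\Omega)\asymp\varepsilon^{1-d}=N^{2(d-1)/(d+s)}$.\hfill\qedsymbol

\appendix

\section{Useful tools}\label{ap:tools}

\subsection{Riesz potentials and the fractional Laplacian}

Let $\nu$ be a finite signed measure with $|\nu|(B(x,r))\leq ar^{d-\sigma}$ for all $x$ and $r$. Since $d-\sigma=s+\sigma$ and $0<\sigma<1$, summation over dyadic annuli gives
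\begin{equation}\label{eq:holder}
  \int_{B(x,r)}K(x-y)\,|\nu|(\mathrm{d}y)\lesssim ar^\sigma,\qquad
  |K*\nu(x)-K*\nu(y)|\lesssim a|x-y|^\sigma.
\end{equation}

The next facts go back to Riesz \cite{Riesz}; see \cite[Ch.~I, \S6 and Ch.~IV, \S5]{Landkof}. The Poisson measure $\pi_{x,r}$ is the probability measure on $\{|y-x|>r\}$ with density proportional to $(|y-x|^2-r^2)^{-\sigma}|y-x|^{-d}$. By \eqref{eq:holder} and scaling, $K*\pi_{x,r}\lesssim r^{-s}$. The Green function of a ball lies between $0$ and $K$. Hence, for the potentials $G$ considered in this article, $\Lambda G\geq-m$ implies
\begin{equation}\label{eq:poisson}
  G(x)\geq\int G\dd\pi_{x,r}-\int_{B(x,r)}K(x-y)m(y)\dd y.
\end{equation}
Suppose that $G$ is $\Lambda$-harmonic in $B(x,r)$, meaning that $\Lambda G=0$ there. The Poisson formula, averaged over the radius, gives
\begin{equation}\label{eq:interior}
  \sup_{B(x,r/2)}\bigl(|G|+r|\nabla G|\bigr)\lesssim\int\frac{r^{2\sigma}|G(y)|}{(r+|y-x|)^{d+2\sigma}}\dd y.
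\end{equation}
If in addition $G\geq0$ on $\R^d$, then the Harnack inequality $\sup_{B(x,r/2)}G\lesssim G(x)$ holds.

\subsection{The edge of the equilibrium measure}\label{ap:edge}

We use the following case of \cite[Theorem 4.4]{Grubb}. Let $\mathsf{P}$ be a classical pseudodifferential operator with symbol $|\xi|^{2a}$ for large $\xi$, where $a>-1$. It has type $a$ and factorization index $a$. If $v\in H^a(\R^d)$ is supported in a smooth body $A$ and $\mathsf{P}v$ is smooth up to the boundary in $A$, then $v\in\mathsf{d}^a\mathcal{C}^\infty(A)$. Here $\mathsf{d}$ is a smooth function, positive inside $A$ and equal to $\dist(\cdot,\partial A)$ near $\partial A$.

On compactly supported distributions, convolution with $K$ is a multiple of such an operator with $a=-\sigma$, up to a smoothing operator. Moreover $\mu_A\in H^{-\sigma}$. This gives \eqref{eq:density} with $w$ Lipschitz, and then $K*\mu_A$ is continuous by \eqref{eq:holder}.

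To see that $w>0$, let $G:=W(A)-K*\mu_A$. It is nonnegative, vanishes on $A$, is $\Lambda$-harmonic outside $A$, and tends to $W(A)$ at infinity. The Poisson formula in exterior tangent balls gives $G\gtrsim\dist(\cdot,A)^\sigma$ near $A$. Hence $\rho_A(x)=\int G(y)J(x-y)\dd y\gtrsim\dist(x,\partial A)^{-\sigma}$.

\subsection{Balayage}\label{ap:bal}

For $y\notin\Omega$ let $P_y$ be the balayage of $\delta_y$ onto $\Omega$. It is a multiple of the Kelvin transform of the equilibrium measure of the inverse of $\Omega$ with respect to $y$, and this inverse is again a smooth body. So $P_y$ has a density, its mass is at most $1$, and $K*P_y=K(\cdot-y)$ everywhere on $\Omega$.

\begin{lemma}[Balayage without loss of mass]\label{le:bal}
For $y\notin\Omega$ there is a probability density $\widehat P_y$ on $\Omega$ such that $K*\widehat P_y-K(\cdot-y)$ is constant on $\Omega$ and
\begin{equation}\label{eq:bal}
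  \widehat P_y(x)\lesssim t(x)^{-\sigma}\bigl(|x-y|^{\sigma-d}+\varepsilon^{d-\sigma}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may take $\varepsilon=1$ and $\Omega=A$. Let $\widehat P_y:=P_y+(1-\int P_y)\rho_A$. The second term is $O(t^{-\sigma})$.

Each interior point $x$ lies in a closed ball $B\subset A$, with center $z$ and a fixed radius $r$, such that $r-|x-z|\gtrsim t(x)$. The balayage of $\delta_y$ onto $B$ is also the balayage of $P_y$ onto $B$, so it dominates $P_y$ on $B$. By Riesz's formula for the ball \cite{Riesz,BGR},
\[
  P_y(x)\lesssim\Bigl(\frac{|y-z|^2-r^2}{r^2-|x-z|^2}\Bigr)^\sigma|x-y|^{-d}
  \lesssim t(x)^{-\sigma}|x-y|^{\sigma-d}(1+|x-y|)^\sigma.
\]
Since $2\sigma<d$, this gives \eqref{eq:bal}.
\end{proof}

\subsection{Fractional and diffuse charges}

The rounding argument below is classical; compare Bach's proof of Lieb's variational principle in \cite{Bach}.

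\begin{lemma}[Rounding]\label{le:round}
Let $k$ be a nonnegative symmetric kernel on a body or a torus, finite off the diagonal. Let $\mu=\sum_ia_i\delta_{x_i}+g\dd x$ have finitely many atoms, with $0\leq a_i\leq1$, $g\geq0$, and integer total mass $n$. Then there are points $y_1,\ldots,y_n$ such that
\[
  \sum_{i\neq j}k(y_i,y_j)\leq\iint_{x\neq y}k\dd\mu\dd\mu.
\]
\end{lemma}

\begin{proof}
Replace $g$ by $l\geq\int g$ independent points with law proportional to $g$, each with weight $l^{-1}\int g$. The expected off-diagonal energy does not increase, so we may assume that $g=0$.

If one weight lies in $(0,1)$, then so does another. Transfer mass between these two points. The energy is a quadratic function of the amount transferred, with leading coefficient $-2k(x_i,x_j)\leq0$. So one of the two weights can be brought to $0$ or $1$ without increasing the energy. We repeat this until all weights are $0$ or $1$.
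\end{proof}

\subsection{The periodic problem}\label{ap:periodic}

The kernel $G_n$ is the periodic function with mean zero such that $\Lambda G_n=\delta_0-1/n$ on the torus of volume $n$. Thus $G_n(x)=n^{-s/d}G_1(n^{-1/d}x)$. In particular $|\xi_n|\leq C_n$ and $G_n\geq-C_n$, where $C_n:=Cn^{-s/d}$. Also $G_n-K\to0$ locally uniformly.

We have $\be>-\infty$, because the potentials of minimizing configurations are uniformly tame, as seen in the proof of the upper bound. To see that $\be<0$, let $n^{1/d}$ be an integer and put one uniform random point in each unit cube. The expected energy per point is $\xi_n-\iint_{[0,1]^d\times[0,1]^d}G_n(x-y)\dd x\dd y$, which has a negative limit.

\begin{lemma}\label{le:periodic}
Let $\Psi$ be periodic with a cube $Q$ as fundamental domain. Suppose that $\varrho+\Lambda\Psi=\sum_ia_i\delta_{x_i}+g\dd x$, with finitely many atoms in $Q$, $0\leq a_i\leq1$, and $g\geq0$ bounded. If $\varrho|Q|$ is a positive integer, then $\en_\Psi(Q)\geq\be\,\varrho^{1+s/d}|Q|$.
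\end{lemma}

\begin{proof}
By scaling, $\varrho=1$. Regard $\mu:=1+\Lambda\Psi$ as a measure of mass $n=l^d|Q|$ on the torus of volume $n$, where $l$ is a positive integer. Then $\Psi-G_n*\mu$ is constant, and so
\[
  l^d\en_\Psi(Q)=\iint_{x\neq y}G_n(x-y)\,\mu(\mathrm{d}x)\mu(\mathrm{d}y)+\xi_n\sum_ia_i^2.
\]
We apply Lemma \ref{le:round} with the kernel $G_n+C_n$ and use $0\leq\sum_ia_i^2\leq n$. This gives $l^d\en_\Psi(Q)\geq n(\be_n-2C_n)$. It remains to divide by $l^d$ and let $l\to\infty$.
\end{proof}

\end{document}
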